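\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\rib}{\mathcal{R}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Collapsibility of star-shaped complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goodrick's conjecture (Problem 5.5(B) in Kirby's list) asserts that every linear triangulation of a star-shaped ball in $\R^d$ is collapsible. We decide it in every dimension.

There are two parts:
\begin{enumerate}
\item The conjecture is true for $d=3$.
\item It is false for every $d\geq 4$. For star-shaped polyhedra that need not be balls, it is false already for $d=3$. The counterexamples are built along the link of a subspace arrangement, and their discrete Morse functions can be forced to have arbitrarily many critical edges.
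\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}
In \cite{chillingworth}, Chillingworth proved that every linear triangulation of a convex $3$-polytope is collapsible. Some geometric hypothesis is needed, since Bing \cite{bing} and Goodrick \cite{goodrick} used knots to produce non-collapsible balls in all dimensions $d\geq 3$.

Goodrick conjectured that, in any dimension, it suffices that the ball be {\em star-shaped} \cite[Problem 5.5(B)]{kirby}. Adiprasito and Benedetti \cite{AB} state the conjecture for all star-shaped polyhedra, balls or not. Both versions are easy in the plane. Beyond it, the strongest result in the literature appears to be their theorem that a star-shaped complex in $\R^d$ becomes collapsible after $d-2$ barycentric subdivisions \cite{AB}.

We settle both versions in all dimensions. In Section \ref{se:three} we show that star-shaped $3$-balls are collapsible without any subdivision. In Section \ref{se:counter} we construct non-collapsible star-shaped $d$-balls for all $d\geq 4$, as well as a non-collapsible star-shaped complex in $\R^3$. Thus, {\em the conjecture holds for balls if and only if $d\leq 3$, and for arbitrary polyhedra if and only if $d\leq 2$}. As a by-product, we find a complete simplicial fan in $\R^4$ which is not constructible. None of our examples is convex.

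In Hultman's paper \cite{hultman}, the link of a subspace arrangement is viewed as a subcomplex of an ambient triangulated sphere and, in the hyperplane case, is shelled in stages cut out by half-spaces. Our positive result also proceeds by half-spaces, in the manner of \cite{chillingworth}. For the negative results we first choose an arrangement of planes and a complex which runs along its link and has far more edges than vertices. Only afterwards do we supply the ambient triangulation.

The use of a knotted subcomplex with few faces as an obstruction to collapsing goes back to \cite{bing,goodrick,lickorish}; see also \cite{BZ}. What is new here is a linear, star-shaped configuration in which knotting is carried by the interiors of the edges, so that many independent copies can share their vertices.

The next section collects the tools, and the arrangement is introduced in Section \ref{se:objects}.

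\section{Preliminaries}
\subsection{Complexes and fans}
A {\em complex} is a finite geometric simplicial complex $K$ in $\R^d$. We call it a {\em triangulation} of its underlying polyhedron $|K|$, and write $f_0(K)$ for its number of vertices. A set $X\subseteq \R^d$ is {\em star-shaped} if it has a point $o$ with $[o,x]\subseteq X$ for all $x\in X$. We always take $o=0$. The topological boundary of $X$ is denoted $\partial X$. Recall that every polytopal complex can be triangulated without new vertices.

\begin{theorem}[see \cite{rohrer}]\label{th:complete}
Every simplicial fan in $\R^d$ is a subfan of a complete simplicial fan.
\end{theorem}

The following consequence is well known.

\begin{lemma}\label{le:extend}
Let $X\subset\R^d$ be a compact polyhedron and $L$ a complex with $\partial X\subseteq |L|\subseteq X$. Then $L$ is a subcomplex of a triangulation of $X$.
\begin{proof}
Take a $d$-simplex $\Delta$ with $X$ in its interior, and place it at height one in $\R^{d+1}$. Complete the fan over $L\cup\partial\Delta$ using Theorem \ref{th:complete}. The cones inside the cone over $\Delta$ give a triangulation of $\Delta$ containing $L$. The relative interior of a face not in $L$ misses $\partial X$, so it lies inside or outside $X$. Hence the faces contained in $X$ triangulate $X$.
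\end{proof}
\end{lemma}

\subsection{Collapsible complexes}
A nonempty face of $K$ is {\em free} if it is properly contained in exactly one face. An {\em elementary collapse} removes these two faces. The complex is {\em collapsible} if elementary collapses reduce it to a vertex. Every contractible subcomplex of a triangulated $2$-sphere, or of the plane, is collapsible.

Consider a matching in the Hasse diagram of the nonempty faces of $K$. It is {\em acyclic} if directing the matched pairs upwards and all other covering pairs downwards creates no directed cycle. Unmatched faces are {\em critical}. Such matchings encode Forman's discrete Morse functions \cite{forman}. Collapsing $K$ to a vertex yields an acyclic matching in which only that vertex is critical.

The next lemma is an instance of the Morse inequalities for cellular sheaves \cite{CGN}. Let $k$ be a field.

\begin{lemma}\label{le:morse}
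Let $L$ be a subcomplex of $K$. Let $\F$ be a sheaf of $k$-vector spaces on $|K|$ which has zero stalks on $|L|$ and is locally constant of rank one on $|K|\setminus|L|$. Then every acyclic matching on $K$ has at least
\[
\dim H^1(|K|;\F)-f_0(L)
\]
critical edges.
\begin{proof}
The cohomology is computed by a cellular cochain complex with one basis vector for each face in $K\setminus L$. An entry of the coboundary matrix is nonzero exactly when the two faces are incident. By acyclicity, the matched pairs of dimensions $(i,i+1)$ with both members outside $L$ index a submatrix which, suitably ordered, is triangular with nonzero diagonal. Their number is therefore at most the rank of the $i$th coboundary map.

Consequently, $\dim H^1$ is at most the number of edges outside $L$ which are not matched with a face outside $L$. Such an edge is either critical or matched with a vertex of $L$.
\end{proof}
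\end{lemma}

\subsection{Ribbon families and colorings}
Our cohomology classes come from a version of Fox colorings for discs with ribbon singularities; cf.\ \cite{fox}.

A {\em sheet} in $\R^d$ is a convex polyhedron of dimension $d-1$, possibly unbounded. A sheet $P$ {\em passes through} a sheet $T$ if $P$ has points strictly on both sides of the hyperplane $\aff T$, and $P\cap\aff T$ lies in the relative interior of $T$. We then call $P\cap T$ a {\em crossing}. A finite set $\rib$ of sheets is a {\em ribbon family} if the following hold:
\begin{itemize}
\item for any two sheets, either exactly one passes through the other, or their intersection lies in the relative boundary of both;
\item no crossing meets a third sheet.
\end{itemize}
Write $|\rib|$ for the union of the sheets and $\partial\rib$ for the union of their relative boundaries. A point of $|\rib|$ is {\em ordinary} if it lies in no crossing.

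The sheets that $P$ passes through cut $P$ into convex {\em pieces}. If $P$ passes through $T$, then $P\cap T$ separates two pieces of $P$ and lies in a single piece of $T$. A {\em coloring} $c$ assigns an element of $k$ to each piece of each sheet, subject to two rules:
\begin{enumerate}
\item[(C1)] If $P$ passes through $T$, the colors of the two pieces of $P$ at $P\cap T$ add up to twice the color of the piece of $T$ containing $P\cap T$.
\item[(C2)] All pieces containing an ordinary point $z$ have the same color, denoted $c(z)$.
\end{enumerate}
The colorings form a vector space. Call $c$ {\em trivial on} a polyhedron $X$ if there is a locally constant function $w:X\setminus|\rib|\to k$ which equals $c(z)$ near every ordinary point $z\in X\cap\partial\rib$.

\begin{theorem}\label{th:coloring}
Let $\rib$ be a ribbon family, $K$ a complex and $L$ a subcomplex with $|L|=|K|\cap\partial\rib$. Let $C$ be a vector space of colorings, no nonzero member of which is trivial on $|K|$. Then every acyclic matching on $K$ has at least $\dim C-f_0(L)$ critical edges.
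\begin{proof}
Let $\G$ be the sheaf on $\R^d$ whose sections over an open set $O$ are the locally constant functions $O\setminus|\rib|\to k$. Call a point {\em regular} if it is ordinary and not in $\partial\rib$. Near such a point $|\rib|$ is a hyperplane, so a section of $\G$ has two values there. Let $\F\subseteq\G$ consist of the functions which vanish near $\partial\rib$ and whose two values at each regular point add up to zero.

The stalks of $\F$ on $\partial\rib$ are zero. Near any other point, $|\rib|$ is empty, a hyperplane, or a union of two hyperplanes. In each case a section of $\F$ is freely determined by its value on one region. Thus $\F$ is locally constant of rank one off $\partial\rib$.

Given a coloring $c$ and a point $z$, define a section $w_z$ of $\G$ on a small ball around $z$ as follows.
\begin{itemize}
\item If $z\notin|\rib|$, let $w_z=0$.
\item If $z$ is ordinary, let $w_z$ be the constant $c(z)$.
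\item If $z\in P\cap T$, where $P$ passes through $T$, let $w_z$ on each side of $\aff T$ be the color of the piece of $P$ on that side.
\end{itemize}
At a regular point $y$ of the ball, the two values of $w_z$ add up to $2c(y)$. For $y\in T$ in the third case this is (C1), and otherwise it is immediate. At a point $y\in\partial\rib$ of the ball, $w_z$ and $w_y$ have the same germ. Hence all differences $w_z-w_{z'}$ are sections of $\F$, and the $w_z$ define a global section of $\G/\F$ which depends linearly on $c$.

Restrict all sheaves to $|K|$ and apply the connecting homomorphism. We obtain a linear map $C\to H^1(|K|;\F)$. If $c$ is in its kernel, the section lifts to a section $w$ of $\G$ over $|K|$. Off $|\rib|$, this is a locally constant function. At $z\in|L|$ it has the same germ as $w_z$, since $\F_z=0$. Thus $c$ is trivial on $|K|$, and $c=0$. Now apply Lemma \ref{le:morse}.
\end{proof}
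\end{theorem}

\section{The objects of study}\label{se:objects}
We begin with six segments in $\R^3$. For $r=\pm1$, put
\[
p_1^r(\rho,u)=\bigl(r\rho,\,u,\,\tfrac{ru}{2}\bigr),\quad
p_2^r(\rho,u)=\bigl(\tfrac{ru}{2},\,r\rho,\,u\bigr),\quad
p_3^r(\rho,u)=\bigl(u,\,\tfrac{ru}{2},\,r\rho\bigr),
\]
with subscripts read modulo $3$. The segment $\tau=\{p_i^r(1,u)\mid -8\leq u\leq 8\}$ is a {\em chord} of {\em type} $i$. Its endpoints are $a_\tau=p_i^r(1,-8)$ and $b_\tau=p_i^r(1,8)$. For all $i$ and all signs $r,s$, we have
\begin{equation}\label{eq:cross}
p_i^r(1,4s)=4\,p_{i+1}^s\bigl(1,\tfrac{rs}{2}\bigr).
\end{equation}
Hence the plane spanned by a chord of type $i$ meets the other five planes in five distinct lines: $u=\pm4\rho$ for type $i+1$, $u=\pm\rho/2$ for type $i-1$, and $u=0$ for type $i$. In particular, no endpoint lies in the plane of another chord.

The cones over the two chords of one type meet only in $0$, since one coordinate has sign $r$. The cones over two chords of different types meet in a {\em crossing ray}, which lies in no third cone. By \eqref{eq:cross}, a crossing ray first meets its {\em near} chord, of type $i+1$, where $|u|=1/2$. Four times as far out it meets its {\em far} chord, of type $i$, where $|u|=4$. Each chord is twice near and twice far.

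Projected to the unit sphere and trimmed to $|u|\leq4$, the chords become six arcs, each ending in the interiors of two others. Such systems of arcs have been studied in connection with visibility problems \cite{TUV}.

Next we make many copies with few endpoints. Fix $d\in\{3,4\}$ and an integer $m\geq19$. Let $V$ be the set of the twelve endpoints, and let $I=\{1,\dots,m\}^V$. For $v\in V$ and $1\leq j\leq m$, choose a linear map $\psi_{v,j}:\R^3\to\R^d$ with $\psi_{v,j}(v)=0$. For $g\in I$, set
\[
\varphi_g=\sum_{v\in V}\psi_{v,g_v}.
\]
The point of this definition is that {\em $\varphi_g(v)$ does not depend on $g_v$}.

Let $A_{g,\tau}$ be the linear span of $\varphi_g(\tau)$, and let $\A$ be the arrangement of all these subspaces. The segments $\varphi_g(\tau)$ project to arcs in the link of $\A$. Call $(g,\sigma)$ and $(h,\tau)$ {\em adjacent} if $\sigma=\tau$ and $g,h$ differ in exactly one coordinate $v$, which is an endpoint of $\tau$. The two segments then share the endpoint $\varphi_g(v)$.

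\begin{lemma}\label{le:generic}
For a generic choice of the maps $\psi_{v,j}$, every $\varphi_g$ is injective, and the following hold for all $g\neq h$ and all chords $\sigma,\tau$.
\begin{enumerate}
\item[(i)] The planes $A_{g,\sigma}$ and $A_{h,\tau}$ are distinct.
\item[(ii)] If $(g,\sigma)$ and $(h,\tau)$ are not adjacent, then $\varphi_g(\sigma)\cap\varphi_h(\tau)=\emptyset$ and, when $d=4$, also $A_{g,\sigma}\cap A_{h,\tau}=\{0\}$.
\item[(iii)] No crossing ray is mapped into $A_{h,\tau}$ by $\varphi_g$.
\end{enumerate}
\begin{proof}
Each requirement follows from the linear or affine independence of certain points. It suffices to see that each independence can be achieved separately. Any linear map can occur as $\varphi_g$, which takes care of injectivity.

Let $D=\{v\mid g_v\neq h_v\}$. The maps $\psi_{v,g_v}$ with $v\in D$ do not occur in $\varphi_h$, so we may vary them while keeping $\varphi_h$ fixed. No crossing ray is parallel to an endpoint, so its image under $\varphi_g$ is arbitrary. This gives (iii).

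If $D$ contains a point which is not an endpoint of $\sigma$, then that point is outside the plane of $\sigma$, and both endpoints of $\varphi_g(\sigma)$ can be placed arbitrarily. The same is true if $D$ contains both endpoints of $\sigma$. These cases, and the symmetric ones for $(h,\tau)$, give (i) and (ii) for all non-adjacent pairs. For an adjacent pair, the endpoint of $\varphi_g(\sigma)$ which is not shared is arbitrary, and (i) follows.
\end{proof}
\end{lemma}

Fix such a choice. On each segment $\varphi_g(\tau)$, mark one point with $|u|<4$ and one with $4<|u|<8$. By (i), we can do this so that the ray through a marked point meets no other segment and is not the image of a crossing ray.

Choose a vector $n\in\R^d$ as follows. If $d=3$, it is parallel to no plane of $\A$ and to no affine plane containing two adjacent segments. If $d=4$, it lies in no $\varphi_g(\R^3)$ and in no linear span of two adjacent segments. For $\varepsilon>0$, define the {\em band}
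\[
B_{g,\tau}=\conv\{\varphi_g(a_\tau),\ \varphi_g(b_\tau)+\varepsilon n,\ \varphi_g(b_\tau)-\varepsilon n\}.
\]
Projecting along $n$, we see that adjacent bands meet only in their common vertex or their common short edge. For small $\varepsilon$, all other pairs of bands are disjoint. The bands therefore form a $2$-dimensional complex. Its $1$-skeleton is denoted $\Gamma$, and
\begin{equation}\label{eq:count}
f_0(\Gamma)\leq 18m^{11},\qquad\text{whereas}\qquad |I|=m^{12}.
\end{equation}

Each marked point, moved in the direction $n$, gives a nearby point on a long edge of its band. We call these the {\em test points}.

\section{Collapsibility in the case of $3$-balls}\label{se:three}
In this section, homology and cohomology have coefficients in $\Z/2$. Let $\xi$ be a linear function on $\R^3$ taking distinct values on the vertices of a complex $K$. Write $K_t$ for the subcomplex induced by the vertices with $\xi\leq t$. It is a deformation retract of $|K|\cap\{\xi\leq t\}$.

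The following is a relative form of Chillingworth's argument \cite{chillingworth}. For a homological treatment of the absolute case, see \cite{ABtight}.

\begin{lemma}\label{le:sweep}
Let $D\subseteq K$ be complexes in $\R^3$. If $H_*(K_t,D_t)=0$ for all $t$, then $K$ collapses to $D$.
\begin{proof}
For a vertex $v$, let $E_v$ be the set of faces in $K\setminus D$ whose highest vertex is $v$. It spans the quotient of the chain complexes of two consecutive pairs $(K_t,D_t)$, so it spans an acyclic chain complex.

We remove the sets $E_v$ in order of decreasing $\xi(v)$. Suppose that $E\neq\emptyset$ is what remains of $E_v$ at some stage. Every remaining face which contains a member of $E$ belongs to $E$. Collapses within $E$ preserve acyclicity, so it suffices to find a free face in $E$. Let $j$ be the largest dimension of a face in $E$. The boundary map is injective in degree $j$, and in particular $j>0$.

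If $j=3$, the sum of the tetrahedra in $E$ has nonzero boundary. Some triangle in $E$ then lies in an odd number of tetrahedra. In $\R^3$ that number must be one.

If $j=2$, form a graph with one node for each edge in $E$, and one extra node representing all other edges at $v$. Each triangle in $E$ joins the nodes of its two edges at $v$. By injectivity, this graph is a forest. It has at least two leaves, and a leaf other than the extra node is a free edge.

If $j=1$, then $E$ consists of $v$ and a single edge, so $v$ is free.
\end{proof}
\end{lemma}

For a star-shaped ball, the complexes $K_t$ need not be contractible below the center. We deal with that part by collapsing it onto the boundary.

\begin{theorem}\label{th:three}
Every triangulation of a star-shaped $3$-ball in $\R^3$ is collapsible.
\begin{proof}
Let $K$ triangulate the ball $X$, and let $S$ be the subcomplex triangulating the $2$-sphere $\partial X$. Choose $\xi$ injective on the set consisting of $0$ and the vertices. If $0$ is a vertex of $S$, we also require it to have neighbors in $S$ on both sides of the plane $\xi=0$. For $t\geq0$ the set $X\cap\{\xi\leq t\}$ is star-shaped, so $K_t$ is contractible. We claim that
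\begin{equation}\label{eq:lower}
H_*(K_t,S_t)=0\qquad\text{for }t<0.
\end{equation}
The cohomology of this pair is the compactly supported cohomology of $W=\inte X\cap\{\xi\leq t\}$. If $x\in\inte X$, then $sx\in\inte X$ for $0<s\leq1$. Hence $x\mapsto tx/\xi(x)$ maps $W$ onto $\inte X\cap\{\xi=t\}$, and every fiber is a half-open interval. Such an interval has no compactly supported cohomology. By the Leray spectral sequence, neither has $W$. This proves \eqref{eq:lower}.

Let $K^-$ and $S^-$ be the subcomplexes of $K$ and $S$ induced by the vertices with $\xi<0$. If $0$ is a vertex, let $\Lambda$ be its link in $K_0$, and let $\Omega$ be the radial projection to the unit sphere of its link in $K$. Then $K_0$ is obtained from $K^-$ by attaching the cone over $\Lambda$, and $\Lambda$ is homotopy equivalent to $\Omega\cap\{\xi<0\}$.

Suppose first that $0$ is not a vertex of $S$. Either $K^-=K_0$, or $0$ is an interior vertex and $\Lambda$ is contractible. In both cases $K^-$ is contractible, so $K$ collapses to $K^-$ by Lemma \ref{le:sweep}. By the same lemma and \eqref{eq:lower}, $K^-$ collapses to $S^-$.

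Now suppose that $0$ is a vertex of $S$. Then $\Omega$ is a disc, and its boundary crosses the equator $\xi=0$, transversally at each intersection. The equator therefore cuts $\Omega$ along disjoint arcs into discs, each containing a part of the boundary of $\Omega$. Thus every component of $\Lambda$ is contractible and contains a vertex $v$ with $[0,v]\in S$. Choose one such edge for each component, and add these edges and the vertex $0$ to $S^-$. Call the result $D$. By construction $H_*(K_0,K^-\cup D)=0$, and
\[
H_*(K^-\cup D,D)=H_*(K^-,S^-)=0.
\]
Hence $H_*(K_0,D)=0$, and so $H_*(K_t,D_t)=0$ for all $t\geq0$. For $t<0$ the same holds by \eqref{eq:lower}. By Lemma \ref{le:sweep}, $K$ collapses to $D$.

In either case $K$ collapses to a subcomplex of the $2$-sphere $S$. This subcomplex is contractible, hence collapsible.
\end{proof}
\end{theorem}

\section{Non-collapsible star-shaped complexes}\label{se:counter}
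We return to the notation of Section \ref{se:objects}. From now on $k=\Z/7$, so that $2^3=4^3=1$. We first show that Theorem \ref{th:three} does not extend from balls to polyhedra.

\begin{theorem}\label{th:poly}
For every $m\geq19$ there is a star-shaped complex in $\R^3$ on which every acyclic matching has at least $m^{11}(m-18)-1$ critical edges. In particular, it is not collapsible.
\begin{proof}
Take $d=3$. For each $g\in I$ and each crossing ray, with near chord $\tau$, take a short subsegment of $\varphi_g(\tau)$ centered where the image of the ray meets it. Call the infinite cone over this subsegment a {\em sector}. By Lemma \ref{le:generic}, we can make the sectors so thin that they meet one another only in $0$, contain no marked point, and meet no segments except their own near and far ones. Then choose $\varepsilon$ small, and let $\rib$ consist of all bands and sectors.

A sector meets the plane of its near band exactly in the chosen subsegment. Thus it passes through that band. The far segment crosses the plane of the sector transversally, at a relative interior point of the sector. Thus the far band passes through the sector. The only other intersections are those of adjacent bands and those of sectors at $0$. Hence $\rib$ is a ribbon family.

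Each sector has an inner and an outer piece, and its far band passes through the outer one. Each band is cut near $u=\pm4$ into a middle piece and two end pieces, and two sectors pass through the middle one.

Given $\lambda\in k^I$, color copy $g$ as follows. End pieces and inner pieces get color $0$. The middle piece of a band of type $i$ gets $4^{-i}\lambda_g$. The outer piece of a sector whose near chord has type $i+1$ gets $2\cdot4^{-i-1}\lambda_g$. At the near band, (C1) holds by definition. At the far band, it reads
\[
0+4^{-i}\lambda_g=2\cdot\bigl(2\cdot4^{-i-1}\lambda_g\bigr).
\]
Rule (C2) holds because distinct pieces share ordinary points only if they are end pieces or inner pieces. We obtain a space $C$ of colorings of dimension $m^{12}$.

The boundary rays of the sectors miss $|\Gamma|$. Surround each by a thin open polyhedral cone with apex $0$ whose closure misses $|\Gamma|$. Remove these open cones from a cube which is centered at $0$ and has all bands in its interior. The result is a star-shaped polyhedron $X$ with $|\Gamma|\subset\inte X$ and $X\cap\partial\rib=|\Gamma|\cup\{0\}$. Triangulate $\partial X$ with $0$ as a vertex. By Lemma \ref{le:extend}, $X$ has a triangulation $K$ containing $L=\Gamma\cup\{0\}$.

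Suppose that the coloring given by $\lambda$ is trivial on $X$, as witnessed by a function $w$. Then $w=0$ near $0$. For small $\varepsilon$, the open segment from $0$ to any test point misses $|\rib|$, and it lies in $X$. Hence every test point has color $0$. Every middle piece contains a test point, so $\lambda=0$. Theorem \ref{th:coloring} and \eqref{eq:count} finish the proof.
\end{proof}
\end{theorem}

The tunnels in this example all end at the center, which is why it is not a ball. In dimension four, the outward shadows of the bands take over the role of the sectors, and no tunnels are needed.

\begin{theorem}\label{th:ball}
For all $d\geq4$ and $m>18(d-3)$ there is a triangulation of a star-shaped $d$-ball in $\R^d$ on which every acyclic matching has at least $m^{11}(m-18(d-3))$ critical edges. In particular, it is not collapsible.
\begin{proof}
Take first $d=4$. Let $L$ be the complex formed by the bands, and let $\rib$ consist of the sheets
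\[
\widehat B_{g,\tau}=\{sx\mid x\in B_{g,\tau},\ s\geq1\}.
\]

\emph{The colorings.} By Lemma \ref{le:generic}, for small $\varepsilon$ the cones over bands in different copies meet only in $0$, unless the bands are adjacent. In that case they meet in the cone over the common face, by the choice of $n$.

Within copy $g$, use coordinates $(x,y)\in\R^3\times\R$ for the point $\varphi_g(x)+\varepsilon yn$. The cone over a band consists of the points $(p_i^r(\rho,u),y)$ with
\[
|u|\leq8\rho,\qquad |y|\leq\frac{\rho}{2}+\frac{u}{16}.
\]
Two such cones can meet only above a crossing ray. Above the point \eqref{eq:cross}, the bound on $|y|$ is at most $3/4$ for the far band, where $\rho=1$ and $|u|=4$. It is at least $15/8$ for the near band, where $\rho=4$ and $|u|=2$. So, apart from $0$, the far cone meets the hyperplane of the near cone only in the relative interior of the near cone. It follows that the far sheet passes through the near sheet, and that $\rib$ is a ribbon family. It also follows that the cones over the faces of $\Gamma$ form a fan.

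Each sheet has a middle piece, where $|u|<4\rho$, and two end pieces. Given $\lambda\in k^I$, give all end pieces color $0$, and give a middle piece of type $i$ in copy $g$ the color $2^{-i}\lambda_g$. Rule (C1) reads $0+2^{-i}\lambda_g=2\cdot2^{-i-1}\lambda_g$, and (C2) only compares end pieces. Again we have a space $C$ of colorings of dimension $m^{12}$.

\emph{The ball.} By Theorem \ref{th:complete}, the fan over $\Gamma$ lies in a complete simplicial fan $\Sigma$. Stellarly subdivide all the other cones of $\Sigma$, in order of decreasing dimension. Afterwards, any cone generated by vertices of $\Gamma$ is the cone over a face of $\Gamma$.

Choose a generator for each ray of $\Sigma$, using the vertices of $\Gamma$ on their rays. Let $\alpha$ and $\beta$ be the functions, linear on each cone, such that $(\alpha,\beta)=(1,0)$ at the vertices of $\Gamma$ and $(\alpha,\beta)=(0,1)$ at the other generators. They are nonnegative, $\alpha+\beta$ vanishes only at $0$, and $\beta$ vanishes exactly on the cone over $|\Gamma|$.

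Suppose that $x$ lies in a band $B$ and $\beta(x)=0$. Then $x=\alpha(x)x'$ with $x'$ on the boundary of some band $B'$. If $B$ and $B'$ are equal or adjacent, then $x=x'$. Otherwise, by the previous step, $B$ is the near and $B'$ the far band of a crossing ray, and $\alpha(x)=1/4$. Thus $\alpha(x)\leq1$, with equality only if $x\in|\Gamma|$.

Take an auxiliary subdivision of $L$ on whose faces $\alpha$ and $\beta$ are linear. Choose $N$ so large that $\alpha+\beta<N$ on $|L|$, and that $\alpha-N\beta<1$ at each vertex of the subdivision where $\beta>0$. Put
\[
\gamma=\max\Bigl(\alpha-N\beta,\ \frac{\alpha+\beta}{N}\Bigr),\qquad X=\{x\in\R^4\mid\gamma(x)\leq1\}.
\]
The function $\gamma$ is piecewise linear, positively homogeneous, and positive off the origin. Hence $X$ is a star-shaped polyhedral ball with boundary $\{\gamma=1\}$. By the choice of $N$,
\[
|L|\subseteq X,\qquad |L|\cap\partial X=|\Gamma|.
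\]
The set $\partial\rib$ consists of $|L|$ and the points $sx$ with $x\in|\Gamma|$ and $s>1$. Therefore $X\cap\partial\rib=|L|$.

The intersections of $X$ with the cones of $\Sigma$ are convex polytopes. They form a polytopal complex in which $\partial X$ is a subcomplex and each edge of $\Gamma$ is an edge. Triangulate $\partial X$ without new vertices. Its union with $L$ is a complex, which extends to a triangulation $K$ of $X$ by Lemma \ref{le:extend}.

\emph{The count.} Suppose that the coloring given by $\lambda$ is trivial on $X$, as witnessed by $w$. For small $\varepsilon$, the segment from $0$ to a test point meets $|\rib|$ only in that point. Hence all test points have color $w(0)$. Some lie in end pieces, and every middle piece contains one, so $\lambda=0$. Theorem \ref{th:coloring} and \eqref{eq:count} give the assertion for $d=4$.

For $d>4$, let $\Delta$ be a $(d-4)$-simplex containing the origin of $\R^{d-4}$. Then $X\times\Delta$ is a star-shaped $d$-ball. Triangulate the polytopal complex $K\times\Delta$ without new vertices. The subcomplex on $|L|\times\Delta$ has at most $18(d-3)m^{11}$ vertices. The sheets $\widehat B_{g,\tau}\times\R^{d-4}$ form a ribbon family with the same colorings as $\rib$, and a coloring which is trivial on $X\times\Delta$ is trivial on $X$. Theorem \ref{th:coloring} applies once more.
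\end{proof}
\end{theorem}

Theorems \ref{th:three}, \ref{th:poly} and \ref{th:ball}, together with the planar case, give the promised answer.

\begin{corollary}\label{co:goodrick}
Let $d\geq1$.
\begin{enumerate}
\item[(i)] All triangulations of star-shaped $d$-balls in $\R^d$ are collapsible if and only if $d\leq3$.
\item[(ii)] All triangulations of star-shaped polyhedra in $\R^d$ are collapsible if and only if $d\leq2$.
\end{enumerate}
\end{corollary}

The ambient spheres in \cite{hultman} come from hyperplane arrangements and are shellable. Whether all complete fans are shellable is a well-known question, recalled for instance in \cite{BDNPP}. Our ambient sphere lacks even the weaker property of constructibility.

\begin{corollary}\label{co:fan}
There is a complete simplicial fan in $\R^4$ whose underlying $3$-sphere is not constructible.
\begin{proof}
Let $S$ be the boundary complex of the $4$-ball $K$ above. The cones over its faces form a complete simplicial fan, and $|S|\cap\partial\rib=|\Gamma|$. Each sheet meets $|S|$ in a disc, namely the radial projection of its band.

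Suppose that $c\in C$ is trivial on $|S|$, as witnessed by $w$. Within $|S|$, the ordinary points of a piece which are not in $|\Gamma|$ form an open disc with at most two disjoint interior slits removed. This set is connected, so $w$ is constant along each of its two sides. Looking near a long edge, we see that both constants equal the color of the piece. Hence $w$ extends to a locally constant function on the complement of a $1$-dimensional polyhedron in $|S|$. That complement is connected, so all pieces have the same color, and $c=0$.

By Theorem \ref{th:coloring}, every acyclic matching on $S$ has a critical edge. Removing a facet from $S$ therefore never leaves a collapsible complex. On the other hand, Benedetti and Ziegler \cite{BZ} proved that a constructible $3$-sphere becomes collapsible when a facet is removed.
\end{proof}
\end{corollary}

Since triangulated $2$-spheres are shellable, the dimension in Corollary \ref{co:fan} is also the smallest possible.

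\end{document}
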